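\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\title[Subconvex bounds for Koecher--Maass series]
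{Subconvex bounds for Koecher--Maass series via counting unipotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a Siegel cusp form of degree $n$, and let $D(s,\chi)$ be its
Koecher--Maass series twisted by a character of large prime conductor $q$.
We show that
\[
D(s,\chi) \ll q^{n(n+1)/4-\delta}
\]
at each point of the critical line, for every $n$ and every $\delta<1/120$.
The convexity exponent is $n(n+1)/4$. When $\chi$ is not real, we save a
proportion of this exponent that does not depend on $n$.
The proof writes the twist as an average over rational points of a
horosphere. Near such a point $F$ can exhibit only a few patterns, while the
character of the determinant contains about $n^2$ independent parameters.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the size of the twisted Koecher--Maass series
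\[
D(s,\chi) := \sum_{T \bmod \SL_n(\Z)}
\frac{a(T)\,u(T)\,\chi(\det 2T)}{\epsilon(T)\,(\det T)^s}
\]
on its critical line $\Re(s)=k/2$. Here $T$ runs over positive definite
half-integral $n\times n$ matrices, $\epsilon(T)$ is the order of the
stabilizer of $T$ in $\SL_n(\Z)$, and
\begin{itemize}
\item $F(Z)=\sum_T a(T)e(\tr TZ)$ is a fixed holomorphic cusp form of weight
  $k$ for $\Symp_{2n}(\Z)$, which need not be a Hecke eigenform;
\item $u$ is a fixed bounded Gr\"ossencharacter in the sense of Maass, such
  as the constant $1$ or a Maass cusp form for $\SL_n(\Z)$;
\item $\chi$ is a non-principal character modulo a large prime $q$.
\end{itemize}

These series go back to Koecher \cite{Koecher} and Maass \cite{Maass}. They
are the Mellin transforms of Siegel modular forms, and they are the input for
the converse theorem in degree two \cite{Imai,DI}. In general they have no
Euler product. Twists by $\chi(\det 2T)$ were studied by Saito \cite{Saito}
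and Katsurada \cite{Katsurada}. The mean square bound for the $a(T)$ gives
absolute convergence for $\Re(s)>k/2+(n+1)/4$, and for non-real $\chi$ there
is a functional equation of conductor $q^{2n}$. The resulting convexity bound
is the estimate
\begin{equation}\label{eq:main}
  D(s,\chi) \ll_{F,u,s,\delta} q^{n(n+1)/4-\delta}
  \qquad (\Re(s)=k/2)
\end{equation}
for every $\delta<0$. The subconvexity problem asks for some $\delta>0$.

For $n=1$ the series is a twisted modular $L$-function. The problem was then
solved by Duke--Friedlander--Iwaniec \cite{DFI}, and Bykovskii
\cite{Bykovskii} obtained every $\delta<1/8$. For lifts from elliptic modular
forms there are explicit formulas for $D(s,\chi)$ \cite{Katsurada}. For a
general cusp form of degree $n\geq 2$ we know of no earlier power saving. We
obtain one in every degree, and it does not deteriorate as the degree grows.

\begin{theorem}\label{thm:1}
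  For every $n\geq 1$, the estimate \eqref{eq:main} is valid for all
  $\delta<1/120$.
\end{theorem}

In large degree the method does much better, and removes a fixed proportion
of the convexity exponent.

\begin{theorem}\label{thm:2}
  There is an absolute constant $c>0$ such that, for every $n\geq 1$ and all
  non-real $\chi$, the estimate \eqref{eq:main} is valid with $\delta=cn^2$.
\end{theorem}

We have not tried to optimize $c$; the proof allows $c=10^{-13}$. Both
theorems are deduced from the estimate
\begin{equation}\label{eq:uniform}
  \sum_T a(T)\chi(\det 2T)e^{-2\pi \tr TY}
  \ll q^{n(n+1)/4-\delta}(\det Y)^{-k/2},
\end{equation}
which we prove for the same $\delta$, uniformly in positive definite $Y$.
When $Y$ is the scalar matrix $1/N$, the mean square bound gives
$N^{n(n+1)/4}(\det Y)^{-k/2}$ for the left side. So for non-real $\chi$,
\eqref{eq:uniform} detects cancellation among matrices with entries of size
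$N$ as soon as $N\geq q^{1-c}$. This is below the P\'olya--Vinogradov range
by a power independent of $n$.

The proof begins by expanding $\chi\circ\det$ in additive characters. This
turns \eqref{eq:uniform} into a bound for the average of
$\psi(\det B)F(B/q+iY)$ over symmetric matrices $B$ modulo $q$, where $\psi$
is a non-principal character. Changing $B$ moves us along a unipotent orbit
in $\Symp_{2n}(\Z)\backslash\Symp_{2n}(\R)$. Such orbits diverge slowly, so
$F$ has only polynomially many local patterns (\S\ref{sec:cells}). It remains
to show that $\psi\circ\det$ very rarely correlates with any one of them.

Moments of short character sums are a tool of Davenport--Erd\H{o}s \cite{DE}
and Burgess \cite{Burgess}. Combining moments with a count of orbit segments
is Sarnak's way of deducing M\"obius disjointness from Chowla's conjecture
\cite{Sarnak}; it was applied to Kloosterman sums by El
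Abdalaoui--Shparlinski--Steiner \cite{ASS}. The view of a twist as a weighted
average over points of a horocycle is taken from Venkatesh \cite{Venkatesh}
and Fouvry--Kowalski--Michel \cite{FKM}. These ideas alone give a saving of
order $1/n$. To do better we apply the correlation test at many shifts of $B$
at once. The outcomes depend on Schur complements, and these are values of a
single random quadratic polynomial, which has about $n^2$ coefficients
(\S\ref{sec:one}, \S\ref{sec:many}).

Our results have some limits. The modulus is prime, the point $s$ is fixed,
and Theorem \ref{thm:2} omits the quadratic character. Also, square-root
cancellation among the classes of each determinant would give the exponent
$n/2$ by convexity alone. We neither assume such cancellation nor reach that
exponent when $n\geq 2$.

Other Dirichlet series without Euler product for which subconvex bounds are
known include the zeta functions of Epstein \cite{Blomer} and Shintani
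\cite{HL}. Blomer--Corbett \cite{BC} study a mean square of untwisted
Koecher--Maass series of degree two as the weight grows.

\section{Preliminaries}

\subsection{Asymptotic notation}
Implied constants may depend on $n,F,u,s$, on an arbitrarily small $\eps>0$,
and on any parameter described as fixed. They never depend on $q$, on a
character modulo $q$, or on $Y$. We assume that $q$ is odd and large.

\subsection{General notation}
Let $e(x):=e^{2\pi ix}$ and $[L]:=\{1,\dots,L\}$. The symbol $\E$ denotes the
uniform average over a finite set. The quadratic character modulo $q$ is
$\eta$, and all multiplicative characters vanish at $0$.

We write $\cS_m(\,\cdot\,)$ for the symmetric $m\times m$ matrices over a
ring, and embed $\cS_m$ in $\cS_{m'}$ as the upper left corner when
$m\leq m'$. We put
\[
d_m:=m(m+1)/2,\qquad d:=d_n,\qquad n_0:=\lceil n/2\rceil .
\]
For a matrix $B$, its transpose is $B^\top$, and $B_{IJ}$ is the submatrix
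with rows in $I$ and columns in $J$. If $B$ is real, then $|B|$ is the largest
absolute value of an entry. The cone of positive definite matrices in
$\cS_n(\R)$ is $\mathcal P$, and $d^*Y$ is its invariant measure. A
Gr\"ossencharacter is a smooth function on $\mathcal P$ that is invariant
under $\SL_n(\Z)$ and positive scalars, and is an eigenfunction of all
invariant differential operators.

\subsection{Symmetric matrices modulo $q$}\label{sec:symmetric}
A symmetric matrix of corank at least $j$ vanishes on some $j$-dimensional
subspace. There are $O(q^{j(m-j)})$ such subspaces of $\Fq^m$, and each
accounts for $q^{d_{m-j}}$ matrices. Hence
\begin{equation}\label{eq:corank}
  \#\{B\in\cS_m(\Fq): \operatorname{corank} B\geq j\}\ll q^{d_m-d_j}.
\end{equation}
We also recall that a symmetric matrix of rank $j$ has an invertible
principal submatrix of size $j$.

For $J\subseteq[n]$ with complement $J'$, let $\cX_J$ be the set of
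$B\in\cS_n(\Fq)$ such that $B_{JJ}$ is invertible. On $\cX_J$ we have the
Schur complement
\begin{equation}\label{eq:schur}
  S(B):=B_{J'J'}-B_{JJ'}^\top B_{JJ}^{-1}B_{JJ'},
  \qquad \det B=\det B_{JJ}\cdot\det S(B).
\end{equation}

\subsection{The cusp form as a function on the group}\label{sec:group}
Let $G:=\Symp_{2n}(\R)$ and $\Gamma:=\Symp_{2n}(\Z)$, and put
$\nu(h):=\left(\begin{smallmatrix}1&h\\0&1\end{smallmatrix}\right)$ for
$h\in\cS_n(\R)$. The function
\[
\varphi(g):=\det(Ci+D)^{-k}F(g\cdot i1_n),\qquad
g=\begin{pmatrix}*&*\\C&D\end{pmatrix}\in G,
\]
is a cusp form on $\Gamma\backslash G$. Thus $\varphi$ and its left-invariant
derivatives decay rapidly on Siegel sets \cite[\S1]{BJ}, and each of them is
bounded on $G$.

By reduction theory there is a compact set $\Omega\subset G$ such that $G$ is
the union of the sets $\Gamma a\Omega$, with $a$ running over the positive
diagonal elements of a Siegel set. Let $\mu(g)$ be the length of a shortest
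nonzero vector of $\Z^{2n}g$. Then $\mu(g)\asymp|a|^{-1}$ on
$\Gamma a\Omega$. Consequently
\begin{equation}\label{eq:mu}
  \varphi(g)\ll\mu(g),\qquad \mu(gg')\ll|g'|\,\mu(g).
\end{equation}
The diagonal torus has dimension $n$. So, after enlarging $\Omega$, the set
$\{g:\mu(g)\geq 1/X\}$ is covered by $O((\log X)^n)$ of the sets
$\Gamma a\Omega$, for every $X\geq2$.

\subsection{Decay near rational points}
\begin{lemma}\label{lem:decay}
  Let $B\in\cS_n(\Z)$, $Y\in\mathcal P$ and $y:=(\det Y)^{1/n}$. Then
  \[
  (\det Y)^{k/2}F(B/q+iY)\ll\exp\bigl(-\max(y,\,q^{-2}y^{-1})\bigr).
  \]
\end{lemma}
\begin{proof}
  Let $f$ be holomorphic on the Siegel upper half-space and periodic under
  $M\cS_n(\Z)$, with $f(Z)\ll(\det\Im Z)^{-k/2}$. In the expansion
  $f(Z)=\sum_T b(T)e(\tr(TZ)/M)$ over half-integral $T$ we have
  $b(T)\ll(\det Y')^{-k/2}e^{2\pi\tr(TY')/M}$ for all $Y'\in\mathcal P$. This
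  forces $b(T)=0$ unless $T$ is positive definite. In that case
  $\det T\geq2^{-n}$, so $\tr TY\geq y/2$. Hence
  $z\mapsto f(zY)e(-yz/2M)$ is bounded and holomorphic on $\Im z\geq1/2$.
  By the Phragm\'en--Lindel\"of principle its value at $z=i$ is at most its
  supremum on $\Im z=1/2$. This gives
  \[
  (\det Y)^{k/2}f(iY)\ll e^{-\pi y/2M}.
  \]
  We apply this to $f_1(Z):=F(Z+B/q)$ with $M=1$. We also apply it to
  $f_2(Z):=(\det Z)^{-k}f_1(-Z^{-1})$, with $M=q^2$ and with $Y^{-1}$ in
  place of $Y$. The function $f_2$ has the required periodicity because
  $\nu(B/q)\left(\begin{smallmatrix}1&0\\q^2C&1\end{smallmatrix}\right)
  \nu(-B/q)\in\Gamma$ for all $C\in\cS_n(\Z)$.
\end{proof}

\section{Division of the proof}

\subsection{A formula for the twist}\label{sec:twist}
Put $F_\chi(Z):=\sum_T a(T)\chi(\det2T)e(\tr TZ)$, so that the left side of
\eqref{eq:uniform} is $F_\chi(iY)$. For $B\in\cS_n(\Z)$ and a non-principal
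character $\psi$ modulo $q$, set
\[
\Phi(B):=(\det Y)^{k/2}F(B/q+iY),\qquad
\Sigma=\Sigma_\psi(Y):=\E_{B\in\cS_n(\Fq)}\,\psi(\det B)\Phi(B).
\]
The function $\Phi$ is bounded and depends only on $B$ modulo $q$. Let
$\kappa$ be the unitary Fourier transform of $\chi\circ\det$ on $\cS_n(\Fq)$.
Fourier inversion gives
\begin{equation}\label{eq:inversion}
  (\det Y)^{k/2}F_\chi(iY)=\chi(2)^nq^{d/2}\,\E_B\,\kappa(B)\Phi(B).
\end{equation}
We describe $\kappa$ in Lemma \ref{lem:gauss} of the appendix. That lemma
bounds the last average by
\[
\begin{cases}
  O(|\Sigma_{\bar\chi}(Y)|+|\Sigma_{\bar\chi\eta}(Y)|)
    &\text{if $\chi$ is non-real,}\\
  O(|\Sigma_\eta(Y)|+q^{-1/2})&\text{if $\chi=\eta$.}
\end{cases}
\]
If $\chi$ is non-real, then so are $\bar\chi$ and $\bar\chi\eta$. Thus
\eqref{eq:uniform} will follow from
\begin{equation}\label{eq:goal}
  \Sigma_\psi(Y)\ll q^{-\delta}\qquad(Y\in\mathcal P).
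\end{equation}
We need this for all non-principal $\psi$ in Theorem \ref{thm:1}, and for
non-real $\psi$ in Theorem \ref{thm:2}.

\subsection{Integral representation}
For large $\Re(s)$, Maass \cite[\S\S6--7, 15]{Maass} shows that
\[
\int_{\mathcal P}e^{-2\pi\tr TY}u(Y^{-1})(\det Y)^s\,d^*Y
=\gamma(s)\,u(T)(\det T)^{-s}.
\]
Here $\gamma(s)$ is a nonzero constant times $(2\pi)^{-ns}$ times a product
of $n$ shifted gamma functions, and it depends only on $u$. In particular
$1/\gamma$ is entire. Unfolding gives, with a constant $c_n>0$,
\begin{equation}\label{eq:mellin}
  c_n\gamma(s)D(s,\chi)=\int_{\SL_n(\Z)\backslash\mathcal P}
  F_\chi(iY)u(Y^{-1})(\det Y)^s\,d^*Y.
\end{equation}
The measure is the product of $dy/y$, where $y=(\det Y)^{1/n}$, and a finite
measure on the determinant one locus. Parseval's identity gives
$\E_B|\kappa(B)|\leq1$. By \eqref{eq:inversion} and Lemma \ref{lem:decay},
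the integral therefore converges for all $s$ and continues $D(s,\chi)$. For
$\Re(s)=k/2$, the part with $y\notin[q^{-3},q]$ is $O(q^{d/2}e^{-q})$. The
remaining part has measure $O(\log q)$. So \eqref{eq:uniform} implies
\eqref{eq:main} with any smaller $\delta$.

\subsection{Reduction of $Y$}
Let $B\in\cS_n(\Z)$ be invertible modulo $q$, and choose $B^*\in\cS_n(\Z)$
with $B^*B\equiv-1\pmod q$. Then
\[
\nu(B^*/q)\begin{pmatrix}0&-1/q\\q&0\end{pmatrix}\nu(-B/q)
=\begin{pmatrix}B^*&-(1+B^*B)/q\\q&-B\end{pmatrix}
\]
lies in $\Gamma$. It takes $B/q+iY$ to $B^*/q+iY^*$, where
$Y^*:=(q^2Y)^{-1}$, with automorphy factor $\det(iqY)^k$. It follows that
\[
|\Sigma_\psi(Y)|=|\Sigma_{\bar\psi}(Y^*)|.
\]
Also $\Sigma_\psi(UYU^\top)=\Sigma_\psi(Y)$ for $U\in\SL_n(\Z)$.

The quadratic forms $(qY)^{-1}$ and $(qY^*)^{-1}=qY$ on $\Z^n$ are dual. By
Mahler's transference theorem \cite[Ch.~VIII]{Cassels}, their successive
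minima satisfy $\lambda_j\lambda^*_{n+1-j}\ll1$. Since $n+1-n_0\geq n_0$, one
of $\lambda_{n_0}$ and $\lambda^*_{n_0}$ is $O(1)$. We replace $(\psi,Y)$ by
$(\bar\psi,Y^*)$ if necessary and pass to a reduced basis. In proving
\eqref{eq:goal} we may then assume, as we do from now on, that
\begin{equation}\label{eq:reduced}
  \text{the first $n_0$ diagonal entries of $(qY)^{-1}$ are $O(1)$.}
\end{equation}

\subsection{Main estimates}
The following two bounds are established in \S\ref{sec:one} and
\S\ref{sec:many}, using the preparations of \S\ref{sec:cells}.

\begin{proposition}\label{prop:one}
  Let $\psi$ be non-principal, fix an integer $\ell\geq1$, and put
  $\alpha:=(2n+1)/d_{n_0}$. For all $H,L\in[q]$,
  \[
  \Sigma\ll L^{-1}+q^\eps
  \Bigl((HL^n)^\alpha\bigl(H^{-\ell}+q^{-1/2}\bigr)\Bigr)^{1/(2\ell)}.
  \]
\end{proposition}

\begin{proposition}\label{prop:many}
  Let $\psi$ be non-real. Fix positive integers $\rho,t,K$ with $K$ even, put
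  $r:=2\rho$ and $m:=K\rho$, and suppose that $r+m+t\leq n_0$. For all
  $L\in[q]$,
  \[
  \Sigma\ll q^{-t^2/2}+q^\eps
  \Bigl(L^{-m^2/4}+(q^rL^n)^{2n+1}q^{K^2t(r+t)-m^2/8}\Bigr)^{1/(2K^2)}.
  \]
\end{proposition}

\subsection{Optimization}
In Proposition \ref{prop:one} take $\ell:=10$, $H:=\lceil q^{1/20}\rceil$ and
$L:=\lceil q^\delta\rceil$. We obtain \eqref{eq:goal} whenever
\[
0<\delta<\frac{10-\alpha}{20(20+n\alpha)}.
\]
If $n=2$, then $\alpha=5$ and the right side is $1/120$. If $n=1$, then
$\alpha=3$. If $n\geq3$, then $n_0\geq2$ and $n\leq2n_0$, so
\[
\alpha\leq\frac{2(4n_0+1)}{n_0(n_0+1)}\leq3,\qquad
n\alpha\leq\frac{4(4n_0+1)}{n_0+1}\leq16.
\]
Thus for $n\neq2$ the right side is at least $7/720>1/120$. This gives
Theorem \ref{thm:1}.

For $n<10^5$, Theorem \ref{thm:2} with $c=10^{-13}$ follows from Theorem
\ref{thm:1}. For $n\geq10^5$ we use Proposition \ref{prop:many} with
\[
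t:=\lfloor n/10^5\rfloor,\qquad \rho:=100t,\qquad K:=480,\qquad
L:=\lceil q^{1/1000}\rceil.
\]
Then $r+m+t=48201t\leq n_0$ and $2n+1\leq4\cdot10^5t$. Each of the numbers
\[
r(2n+1),\qquad n(2n+1)/1000,\qquad K^2t(r+t)
\]
is at most $8\cdot10^7t^2$, whereas $m^2/8=2.88\cdot10^8t^2$. The expression
in large parentheses is therefore $O(L^{-m^2/4})=O(q^{-576000t^2})$. As
$2K^2=460800$, we obtain \eqref{eq:goal} with
$\delta=t^2/2\geq10^{-11}n^2$. This gives Theorem \ref{thm:2}.

\section{Local patterns of $\Phi$}\label{sec:cells}

In this section $1\leq r\leq n_0$ and $H,L\in[q]$. We consider the shifts
\[
\cH:=\{v+h:\ v\in\cS_r(\Z),\ |v|\leq H,\ \ h\in\cS_{n_0}(\Z),\ |h|\leq L\}.
\]

\subsection{Counting orbit segments}
\begin{lemma}\label{lem:cells}
  There is a partition of $\cS_n(\Fq)$ into
  \begin{equation}\label{eq:cells}
    O\bigl(q^\eps(H^rL^n)^{2n+1}\bigr)
  \end{equation}
  cells with the following property. To each cell $\cC$ is attached a set
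  $W_\cC$ of $O(1)$ functions $w:\cH\to\mathbb C$ with $|w|\leq1$, such that
  \[
  \Phi(B+\xi)=\sum_{w\in W_\cC}c_w(B)\,w(\xi)+O(q^{-n^2})
  \qquad(B\in\cC,\ \xi\in\cH)
  \]
  with coefficients $c_w(B)\ll1$.
\end{lemma}

\begin{proof}
  Write $(qY)^{-1}=R^\top R$, where $R$ is upper triangular with positive
  diagonal. For $B\in\cS_n(\Z)$ and $\xi\in\cH$, put
  \[
  g_B:=\nu(B/q)\diag(q^{-1/2}R^{-1},\,q^{1/2}R^\top),\qquad
  \tilde\xi:=R\xi R^\top .
  \]
  The coset $\Gamma g_B$ depends only on $B$ modulo $q$, and
  \[
  \Phi(B+\xi)=\varphi(g_{B+\xi})=\varphi(g_B\nu(\tilde\xi)).
  \]
  By \eqref{eq:reduced}, the first $n_0$ columns of $R$ are bounded. Since
  $R$ is triangular, for $\xi=v+h\in\cH$ we have
  \begin{equation}\label{eq:shape}
    \tilde v\in\cS_r(\R),\qquad|\tilde v|\ll H,\qquad|\tilde h|\ll L.
  \end{equation}

  \emph{The cusp.} If $\mu(g_B)<q^{-n^2-1}$, then $\Phi(B+\xi)\ll q^{-n^2}$
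  by \eqref{eq:mu}. These $B$ form one cell, with $W_\cC$ empty. By
  \S\ref{sec:group}, the other $g_B$ lie in $O((\log q)^n)$ sets
  $\Gamma a\Omega$.

  \emph{An adapted norm.} On the Lie algebra $\mathfrak g$ of $G$ define
  \[
  \|X\|:=\max_{\xi\in\cH}|\nu(-\tilde\xi)X\nu(\tilde\xi)|\ \geq\ |X|,
  \qquad \mathcal B_\tau:=\{X:\|X\|\leq\tau\}.
  \]
  Write
  $X=\left(\begin{smallmatrix}X_0&X_+\\X_-&-X_0^\top\end{smallmatrix}\right)$
  with $X_\pm$ symmetric. For $z\in\cS_n(\R)$ we have
  \[
  \nu(-z)X\nu(z)=\begin{pmatrix}
  X_0-zX_-&X_++X_0z+zX_0^\top-zX_-z\\X_-&X_-z-X_0^\top\end{pmatrix}.
  \]
  Put $L_i:=HL$ for $i\leq r$ and $L_i:=L$ for $i>r$. By \eqref{eq:shape},
  $\tilde\xi_{ij}\ll\min(L_i,L_j)$. Hence $\|X\|\ll1$ on the box
  \[
  |(X_+)_{ij}|\leq1,\qquad|(X_0)_{ij}|\leq1/L_j,\qquad
  |(X_-)_{ij}|\leq1/(L_iL_j).
  \]
  The volume of this box is $\asymp(L_1\cdots L_n)^{-n-(n+1)}$, so
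  \[
  \vol(\mathcal B_\tau)\gg\tau^{\dim\mathfrak g}(H^rL^n)^{-(2n+1)}.
  \]

  \emph{Covering.} Take $\tau:=q^{-\eps/(2\dim\mathfrak g)}$. The
  Campbell--Hausdorff series commutes with conjugation, so
  $\exp(\mathcal B_\tau)\exp(\mathcal B_\tau)\subseteq
  \exp(\mathcal B_{3\tau})$ for large $q$. In each $a\Omega$ choose a maximal
  family of points $g$ for which the subsets $g\exp(\mathcal B_\tau)$ of $G$
  are disjoint. Comparing Haar measures, the family has
  $O(1/\vol(\mathcal B_\tau))$ members. By maximality the sets
  $g\exp(\mathcal B_{3\tau})$ cover $a\Omega$. We assign each remaining $B$
  to one $g$ with $g_B\in\Gamma g\exp(\mathcal B_{3\tau})$. This defines the
  cells, and their number satisfies \eqref{eq:cells}.

  \emph{Taylor expansion.} By Auerbach's lemma, $\mathfrak g$ has a basis
  $(Z_i)$ with $\|Z_i\|=1$ and $|\theta_i|\leq\|\sum_j\theta_jZ_j\|$ for all
  real $\theta_j$. Put $Z_i^\xi:=\nu(-\tilde\xi)Z_i\nu(\tilde\xi)$, so that
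  $|Z_i^\xi|\leq1$. If $B$ is assigned to $g$, then there are
  $\theta_i=\theta_i(B)\ll\tau$ with
  \[
  \Phi(B+\xi)=\varphi\Bigl(g\nu(\tilde\xi)
  \exp\Bigl(\sum_i\theta_iZ_i^\xi\Bigr)\Bigr).
  \]
  Fix $M$ with $\tau^M\leq q^{-n^2}$. The derivatives of $\varphi$ are
  bounded, so Taylor's formula gives
  \[
  \Phi(B+\xi)=\sum_{0\leq j<M}\ \sum_{i_1,\dots,i_j}
  \frac{\theta_{i_1}\cdots\theta_{i_j}}{j!}\,
  (Z_{i_1}^\xi\cdots Z_{i_j}^\xi\varphi)(g\nu(\tilde\xi))+O(q^{-n^2}).
  \]
  The $O(1)$ derivatives here are bounded functions of $\xi$, and they depend
  on $B$ only through $g$. Suitable constant multiples of them form $W_\cC$.
\end{proof}

\subsection{Averaging over a corner}
Let $V\subset\cS_r(\Z)$ be the set of matrices with all entries in $[H]$, and
put
\[
\cA(B):=\E_{v\in V}\,\psi(\det(B+v))\Phi(B+v).
\]
Then $\cA(B)\ll1$ and $\Sigma=\E_B\cA(B)$. For $J\subseteq\{r+1,\dots,n\}$,
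set
\[
\sigma_J:=\E_{B\in\cX_J}|\cA(B)|.
\]
Call $h\in\cS_{n_0}(\Z)$ \emph{admissible} if $|h|\leq L$ and $h_{JJ}=0$.
Translation by an admissible $h$ preserves $\cX_J$, so
\begin{equation}\label{eq:shift}
  \sigma_J=\E_{B\in\cX_J}|\cA(B+h)|.
\end{equation}
By \eqref{eq:schur}, $\det(B+h+v)=\det B_{JJ}\cdot\det(S(B+h)+v)$. Lemma
\ref{lem:cells} therefore gives
\begin{equation}\label{eq:majorant}
  \cA(B+h)\ll\beta_{\cC,h}(S(B+h))\qquad(B\in\cC\cap\cX_J),
\end{equation}
where
\[
\beta_{\cC,h}(S):=q^{-n^2}+\sum_{w\in W_\cC}
\bigl|\E_{v\in V}\,\psi(\det(S+v))\,w(v+h)\bigr|.
\]
Once the cell and the shift are given, this majorant depends on $B$ only
through a Schur complement.

\section{Estimates with a corner of size one}\label{sec:one}
This section contains the proof of Proposition \ref{prop:one}. We take $r=1$
and $J=\{2,\dots,n\}$. By \eqref{eq:corank},
\begin{equation}\label{eq:one-start}
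  \Sigma\ll\sigma_J+q^{-1}.
\end{equation}

\subsection{A random quadratic polynomial}
Put $m:=n_0-1$ and $N:=d_{n_0}$. The space $\mathcal Q$ of polynomials of
degree at most two in $m$ variables over $\Fq$ has dimension $N$. We pad each
$x\in[L]^m$ with zeros to a column of length $n-1$. The matrix
$h(x):=\left(\begin{smallmatrix}0&x^\top\\x&0\end{smallmatrix}\right)$ is then
admissible. Write $B\in\cX_J$ as
$\left(\begin{smallmatrix}b&p^\top\\p&Q^{-1}\end{smallmatrix}\right)$. Then
\[
S(B+h(x))=(b-p^\top Qp)-2(Qp)^\top x-x^\top Qx=:P_B(x).
\]
The map $B\mapsto(b-p^\top Qp,\,Qp,\,Q)$ is a bijection from $\cX_J$ onto the
set of triples whose last entry is invertible. By \eqref{eq:corank}, these
form a proportion $\gg1$ of all triples. Hence
\begin{equation}\label{eq:dominated}
  \E_{B\in\cX_J}\Psi(P_B)\ll\E_{P\in\mathcal Q}\Psi(P)
  \quad\text{for every $\Psi:\mathcal Q\to[0,\infty)$.}
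\end{equation}

\subsection{Choosing independent shifts}
Call $\mathbf x=(x_1,\dots,x_N)\in([L]^m)^N$ \emph{generic} if the
evaluations at $x_1,\dots,x_N$ are linearly independent on $\mathcal Q$. In
that case $P(x_1),\dots,P(x_N)$ are independent and uniformly distributed in
$\Fq$ when $P$ is uniform in $\mathcal Q$.

Suppose that $j<N$ and that the evaluations at $x_1,\dots,x_j$ are
independent. Some nonzero $P\in\mathcal Q$ vanishes at these points, and every
$x_{j+1}$ with $P(x_{j+1})\neq0$ extends the independent family. By the
Schwartz--Zippel lemma, $P$ vanishes on at most a proportion $2/L$ of
$[L]^m$. Summing over $x_N,\dots,x_1$ in turn, we find for every
$f:[L]^m\to[0,C]$ that
\[
\E_{\mathbf x}\,1_{\mathbf x\text{ generic}}\prod_{j\leq N}f(x_j)
\geq\bigl(\E_xf(x)-2C/L\bigr)_+^N.
\]
We apply this to $f(x)=|\cA(B+h(x))|$ with $C=\sup|\varphi|$, and average
over $B$. By \eqref{eq:shift} and Jensen's inequality,
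\begin{equation}\label{eq:one-holder}
  (\sigma_J-2C/L)_+^{2\ell N}\leq
  \E_{\mathbf x}\,1_{\mathbf x\text{ generic}}\ \E_{B\in\cX_J}
  \prod_{j\leq N}|\cA(B+h(x_j))|^{2\ell}.
\end{equation}

\subsection{Application of the Weil bound}
Fix a generic $\mathbf x$. We split the average over $B$ into cells and apply
\eqref{eq:majorant}. By positivity we may then drop the condition $B\in\cC$.
Using \eqref{eq:dominated} and independence, we see that the inner average in
\eqref{eq:one-holder} is
\[
\ll\sum_\cC\E_{P\in\mathcal Q}\prod_{j\leq N}
\beta_{\cC,h(x_j)}(P(x_j))^{2\ell}
=\sum_\cC\prod_{j\leq N}\E_{S\in\Fq}\,\beta_{\cC,h(x_j)}(S)^{2\ell}.
\]
By Lemma \ref{lem:moments}(i) and \eqref{eq:cells}, this is
\[
\ll q^\eps(HL^n)^{2n+1}(H^{-\ell}+q^{-1/2})^N.
\]
Taking $(2\ell N)$th roots and using \eqref{eq:one-start} proves Proposition
\ref{prop:one}.

\section{Estimates with a large corner}\label{sec:many}
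We turn to Proposition \ref{prop:many}. Here $r=2\rho$ and $H=q$, so $V$ is a
set of representatives for $\cS_r(\Fq)$.

\subsection{Removing singular matrices}
By \eqref{eq:corank}, the lower right block of $B$ of size $n-r$ has corank at
most $t$, apart from a proportion $O(q^{-t^2/2})$ of the $B$. By
\S\ref{sec:symmetric}, each remaining $B$ lies in $\cX_J$ for some
$J\subseteq\{r+1,\dots,n\}$ with $|J'|\leq r+t$. There are $O(1)$ such $J$,
so
\begin{equation}\label{eq:many-start}
  \Sigma\ll q^{-t^2/2}+\max_J\sigma_J.
\end{equation}
Fix one of them. Since $r+m+t\leq n_0$, there is a set
$M\subseteq J\cap[n_0]$ with $|M|=m$.

\subsection{H\"older}
Put $I_1:=\{1,\dots,\rho\}$ and $I_2:=\{\rho+1,\dots,2\rho\}$. Let $x$ and
$y$ run over the $J\times[\rho]$ matrices whose entries lie in $[L]$ on the
rows in $M$ and vanish on the other rows. Let $h(x,y)$ be the symmetric
matrix with $h(x,y)_{JI_1}=x$ and $h(x,y)_{JI_2}=y$, and with no other
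nonzero entries except those forced by symmetry. It is admissible.

We use the convexity argument of K\H{o}v\'ari--S\'os--Tur\'an \cite{KST}. For
$f\geq0$,
\[
\E_{\substack{x_1,\dots,x_K\\y_1,\dots,y_K}}\prod_{i,j}f(x_i,y_j)
=\E_{x_1,\dots,x_K}\Bigl(\E_y\prod_if(x_i,y)\Bigr)^K
\geq\bigl(\E_y(\E_xf)^K\bigr)^K\geq(\E_{x,y}f)^{K^2}.
\]
Write $h_{ij}:=h(x_i,y_j)$. With \eqref{eq:shift} and Jensen's inequality we
obtain
\begin{equation}\label{eq:many-holder}
  \sigma_J^{2K^2}\leq\E_{B\in\cX_J}\
  \E_{\substack{x_1,\dots,x_K\\y_1,\dots,y_K}}\
  \prod_{i,j\leq K}|\cA(B+h_{ij})|^2.
\end{equation}
Put $Q:=B_{JJ}^{-1}$. It is uniform among invertible symmetric matrices, and
it is independent of the entries of $B$ outside $B_{JJ}$. By
\eqref{eq:schur}, the block $S(B+h_{ij})_{I_1I_2}$ equals
\begin{equation}\label{eq:blocks}
  Z_{ij}(Q):=B_{I_1I_2}-(B_{JI_1}+x_i)^\top Q\,(B_{JI_2}+y_j).
\end{equation}

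\subsection{Degenerate shifts}
Let $U_1\subseteq\Fq^J$ be the span of the $m=K\rho$ columns of the matrices
$B_{JI_1}+x_i$. Define $U_2$ in the same way from the $B_{JI_2}+y_j$. Neither
space depends on $Q$. Call the shifts \emph{degenerate} if $\dim U_1<m/2$ or
$\dim U_2<m/2$.

Fix $B$, and restrict the columns spanning $U_1$ to the rows in $M$. This
gives an $m\times m$ matrix with independent entries, each uniform on $L$
residue classes. If its rank is less than $m/2$, then some $m/2$ of its
columns span the others. A subspace of dimension at most $m/2$ projects
injectively onto some $m/2$ coordinates. So each of the other $m/2$ columns
lies in that span with probability at most $L^{-m/2}$, independently. The
same applies to $U_2$. The degenerate shifts therefore contribute
\begin{equation}\label{eq:degenerate}
  O(L^{-m^2/4})
\end{equation}
to \eqref{eq:many-holder}.

\subsection{Nondegenerate shifts}
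Fix the entries of $B$ outside $B_{JJ}$, and fix nondegenerate shifts. By
\eqref{eq:blocks}, the tuple $(Z_{ij}(Q))_{i,j}$ determines the restriction
of the bilinear form $Q$ to $U_1\times U_2$. Choose a basis of $\Fq^J$ that
contains bases of both $U_1$ and $U_2$. In this basis the restriction consists
of $\dim U_1\dim U_2\geq m^2/4$ entries of $Q$, and symmetry identifies these
at most in pairs. Since the invertible $Q$ have density $\gg1$,
\begin{equation}\label{eq:fibre}
  \text{each value of $(Z_{ij}(Q))_{i,j}$ has probability $O(q^{-m^2/8})$.}
\end{equation}

For a $\rho\times\rho$ matrix $Z$, let $b_{\cC,h}(Z)$ be the sum of
$\beta_{\cC,h}(S)^2$ over all symmetric $J'\times J'$ matrices $S$ with
$S_{I_1I_2}=Z$. By \eqref{eq:majorant},
\[
|\cA(B+h_{ij})|^2\ll b_{\cC,h_{ij}}(Z_{ij}(Q))\qquad(B\in\cC).
\]
By Lemma \ref{lem:moments}(ii),
\[
\sum_Zb_{\cC,h}(Z)\ll q^{d_{r+t}-d_r}\leq q^{t(r+t)}.
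\]
We split the average over $Q$ into cells and drop the condition $B\in\cC$ by
positivity. Then \eqref{eq:fibre} and \eqref{eq:cells} give
\begin{align*}
\E_Q\prod_{i,j}|\cA(B+h_{ij})|^2
&\ll\sum_\cC q^{-m^2/8}\prod_{i,j}\sum_Zb_{\cC,h_{ij}}(Z)\\
&\ll q^\eps(q^rL^n)^{2n+1}q^{K^2t(r+t)-m^2/8}.
\end{align*}
We insert this and \eqref{eq:degenerate} into \eqref{eq:many-holder}, and
recall \eqref{eq:many-start}. This proves Proposition \ref{prop:many}, and
with it Theorem \ref{thm:2}.

\appendix
\section{Characters of determinants}
For $1\leq m\leq n$ and a function $f$ on $\cS_m(\Fq)$, put
\[
\hat f(B):=q^{-d_m/2}\sum_{T\in\cS_m(\Fq)}f(T)\,e(-\tr(BT)/q).
\]
The trace pairing is nondegenerate because $q$ is odd, so
$\E|\hat f|^2=\E|f|^2$. Saito \cite{Saito} evaluates the transform of
$\chi\circ\det$. We need only its shape, which follows from equivariance.

\begin{lemma}\label{lem:gauss}
  Let $\kappa$ be the transform of $\chi\circ\det$, with $\chi$
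  non-principal.
  \begin{enumerate}
  \item[(i)] If $\chi$ is non-real, then
    $\kappa(B)=c_1\bar\chi(\det B)+c_2\bar\chi\eta(\det B)$ for all $B$, with
    $c_1,c_2\ll1$.
  \item[(ii)] If $\chi=\eta$, then $\kappa(B)=c_1\eta(\det B)+E(B)$, with
    $c_1\ll1$ and $\E|E|\ll q^{-1/2}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  A change of variables gives
  \begin{equation}\label{eq:equivariance}
    \kappa(gBg^\top)=\bar\chi(\det g)^2\kappa(B)\qquad(g\in\GL_m(\Fq)).
  \end{equation}
  The invertible $B$ form two orbits, distinguished by $\eta(\det B)$. Each
  has density $1/2+O(1/q)$, as one sees from \eqref{eq:corank} and
  \eqref{eq:schur} by varying the upper left entry. By
  \eqref{eq:equivariance}, $\chi(\det B)\kappa(B)$ is constant on each orbit,
  and by Parseval the two constants are $O(1)$. So the formula in (i) holds
  for invertible $B$, whether or not $\chi$ is real.

  A singular $B$ is fixed by elements $g$ of every nonzero determinant. If
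  $\chi$ is non-real, then \eqref{eq:equivariance} forces $\kappa(B)=0$. This
  proves (i).

  If $\chi=\eta$, then $\kappa=c_1\,\eta\circ\det+c_2+E'$, where $E'$ is
  supported on singular matrices and $\E|E'|^2\ll1$. Cauchy--Schwarz and
  \eqref{eq:corank} give $\E|E'|\ll q^{-1/2}$. Fourier inversion at $T=0$
  gives $\E\kappa=0$, and we saw that $\E\,\eta(\det B)\ll1/q$. Hence
  $c_2\ll q^{-1/2}$, which proves (ii).
\end{proof}

\begin{lemma}\label{lem:moments}
  Let $\psi$ be non-principal, and let $w$ be a function with $|w|\leq1$.
  \begin{enumerate}
  \item[(i)] For $H\in[q]$ and fixed $\ell\geq1$,
    \[
    \E_{S\in\Fq}\bigl|\E_{v\in[H]}\,\psi(S+v)w(v)\bigr|^{2\ell}
    \ll H^{-\ell}+q^{-1/2}.
    \]
  \item[(ii)] If $\psi$ is non-real and $1\leq r\leq m\leq n$, then
    \[
    \sum_{S\in\cS_m(\Fq)}
    \bigl|\E_{v\in\cS_r(\Fq)}\,\psi(\det(S+v))w(v)\bigr|^2\ll q^{d_m-d_r}.
    \]
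  \end{enumerate}
\end{lemma}
\begin{proof}
  For (i) we follow \cite{DE} and expand the power. There are $O(H^\ell)$
  tuples $(v_1,\dots,v_{2\ell})$ in which every value occurs at least twice,
  and we bound their contribution trivially. In any other tuple some value
  occurs exactly once. The polynomial
  $\prod_{i\leq\ell}(S+v_i)(S+v_{\ell+i})^{q-2}$ then has a root whose
  multiplicity is prime to the order of $\psi$, and it has at most $2\ell$
  distinct roots. By Weil's bound \cite[Theorem 11.23]{IK}, the sum of $\psi$
  over its values is at most $2\ell q^{1/2}$ in absolute value.

  For (ii), the inner average is the convolution of $f:=\psi\circ\det$ with a
  function $\omega$ on $\cS_m(\Fq)$ such that $\sum|\omega|^2\leq q^{-d_r}$.
  By Parseval, the left side is at most
  $q^{d_m}\max|\hat f|^2\sum|\omega|^2$. Lemma \ref{lem:gauss}(i) shows that
  $\hat f\ll1$.
\end{proof}

\end{document}
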